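# Finite-time type II blow-up, with any number of bubbles, for the energy-critical wave equation in all dimensions $d\ge 6$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge6$ and $J\ge1$ we construct radial solutions of the focusing energy-critical wave equation on $\mathbb R^{1+d}$ that stay bounded in the energy space and blow up in finite time by concentrating $J$ concentric ground states. There is a continuum of rates. The same proof gives finite-time bubble towers of any height for $k$-equivariant wave maps with $k\ge3$. We use the renormalization idea of Krieger, Schlag and Tataru to make the error vanish to high order on the axis $r=0$. We then remove the error by solving the wave equation in the radial direction.

## 1. Introduction

Consider
$$u_{tt}-\Delta u=|u|^{\frac4{d-2}}u\qquad\text{on }\mathbb R^{1+d},\tag{1.1}$$
with ground states
$$W_\lambda(r)=\Big(\frac{\sqrt{d(d-2)}\,\lambda}{\lambda^2+r^2}\Big)^{\frac{d-2}2}.$$
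A finite-time blow-up is of *type II* if $(u,u_t)$ stays bounded in $\dot H^1\times L^2$. By soliton resolution (see [DKM, JL] and the references there), a radial type II solution is asymptotically a fixed radiation term plus a sum of $J\ge1$ bubbles $\pm W_{\lambda_j(t)}$ at separated scales. That theorem does not say whether such solutions exist, or which $J$ occur.

### Previous results

Finite-time type II blow-up was constructed

- for $d=3$ by Krieger, Schlag and Tataru [KST1], with the full range of power rates in [KS];
- for $d=4$ by Hillairet and Raphaël [HR];
- for $d=5$ by Jendrej [J1];
- for $d=4,5$, with prescribed power rates, by Samuelian [S1].

All these solutions have one bubble. In dimension three, Shen [Sh] excluded radial multi-bubbles, and concentric blow-up is studied in the recent preprint [CHS].

For $d\ge6$, to my knowledge, no finite-time type II solution was known, even with one bubble. Jendrej's two-bubble solutions [J2] concentrate in infinite time. Samuelian's 2026 thesis [S2, Chapter 2] records that finite-time type II blow-up has not been exhibited for $d=6$, and lists no construction in higher dimensions. Wang [W] suggested that it might not exist for $d\ge6$.

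There is a parallel question for $k$-equivariant wave maps $\mathbb R^{1+2}\to\mathbb S^2$,
$$z_{tt}-z_{rr}-\frac{z_r}r+k^2\,\frac{\sin 2z}{2r^2}=0.\tag{1.2}$$
One-bubble blow-up is due to [KST2, RS, RR]. Finite-time towers are known for $k=2$, by Jendrej and Krieger [JK] for two bubbles and by Krieger and Palacios [KP] for any number. For $k\ge3$, the known towers concentrate in infinite time (Jendrej [J2], Hwang and Kim [HK]).

### New results

The blow-up time is $t=0$, approached from $t>0$.

**Theorem 1.** *Let $d\ge6$, $J\ge1$, $\delta>0$, and*
$$\frac1{d-2}<\beta<\frac1{d-6}\qquad(\text{no upper bound if }d=6).$$
*There are $t_0>0$, a radial pair $(u_0^*,u_1^*)$ of norm less than $\delta$ in $\dot H^1\times L^2$, and a radial solution $(u,u_t)\in C((0,t_0];\dot H^1\times L^2)$ of (1.1) such that*
$$\lim_{t\to0^+}\Big(\Big\|u(t)-\sum_{j=1}^JW_{\lambda_j(t)}-u_0^*\Big\|_{\dot H^1}+\|u_t(t)-u_1^*\|_{L^2}\Big)=0 .$$
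*Here $\lambda_1(t)=t|\log t|^{-\beta}$. For $j\ge2$ one has $\lambda_j/\lambda_{j-1}\to0$, and more precisely:*

- *If $d\ge7$, then $\lambda_j(t)=c_j\,t|\log t|^{-\beta_j}$, where $\beta_1=\beta$, $\beta_j=\frac{(d-2)\beta_{j-1}+2}{d-6}$, and $c_j>0$ is given by (2.5).*
- *If $d=6$, then $\lambda_j''=30\lambda_j/\lambda_{j-1}^2$ and $\log\lambda_j(t)\sim-\sqrt{30}\int_t^{t_0}\lambda_{j-1}(t')^{-1}dt'$.*

**Theorem 2.** *Let $k\ge3$ and $J\ge1$ be integers, and let $\frac1{2k}<\beta<\frac1{2k-4}$. There is a finite-energy solution of (1.2) on an interval $(0,t_0]$ such that, in the energy norm (2.2),*
$$(z,z_t)(t)=\Big(\sum_{j=1}^J(-1)^{J-j}\,2\arctan\frac{r^k}{\lambda_j(t)^k},\ 0\Big)+(z_0^*,z_1^*)+o(1)\qquad(t\to0^+).$$
*Here $\lambda_j(t)=c_jt|\log t|^{-\beta_j}$, with $c_1=1$, $\beta_1=\beta$, and the other constants given by (2.5). The radiation $(z_0^*,z_1^*)$ can be taken arbitrarily small.*

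As in [KST1], these are energy-class solutions. We make no claim about smoothness across the light cone, stability, or other sign patterns.

### Method

The key idea of [KST1] is to prescribe the rate and improve the bubble before perturbing around it. One solves a sequence of ordinary differential equations outward from $r=0$, treating time derivatives as source terms, until the error is so small that a lossy linear estimate suffices. We use this idea with two changes.

First, our ordinary differential equations are nonlinear. For $d\ge7$ we prescribe only the value of the solution on the axis. The correction generated by the innermost bubble then grows into the next bubble, and so on.

Second, we remove the final error by integrating outward from the axis as well. The loss in this step is a fixed power of $t/r$, and renormalization supplies any such power. No spectral theory is needed, and the unstable eigenvalues play no role.

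Several other ingredients have precedents. Rates $t|\log t|^{-\beta}$ appear for Yang–Mills fields in [KST3]. Exchanging the roles of $t$ and $r$ is a classical device for radial waves. Emden–Fowler variables are used for elliptic towers in [DDM]. For $d=6$, the law for $\lambda_j$ is that of [J2], and inserting exponentially small bubbles one at a time follows [JK, KP].

## 2. Set-up

### A common equation

We treat two cases together.

**(N)** Put $k=\frac{d-2}2$, $z=r^ku$, and
$$g(z)=k^2z-|z|^{2/k}z,\quad \kappa=(d(d-2))^{k/2},\quad Q(x)=\kappa(2\cosh x)^{-k},\quad \iota_j=1 .$$
Then $r^kW_\lambda(r)=Q(\log(r/\lambda))$.

**(W)** Put
$$g(z)=k^2\sin z\cos z,\quad\kappa=2,\quad Q(x)=2\arctan e^{kx},\quad \iota_j=(-1)^{J-j}.$$

In both cases $k\ge2$, $Q''=g(Q)$, and $Q(x)\sim\kappa e^{kx}$ as $x\to-\infty$. The equation is
$$\mathcal R(z):=-r^2\Big(z_{tt}-z_{rr}-\frac{z_r}r\Big)-g(z)=0.\tag{2.1}$$
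We use the norm
$$\|(z_0,z_1)\|_{\mathcal E}^2=\int_0^\infty\big(z_0^2+(r\partial_rz_0)^2+(rz_1)^2\big)\frac{dr}r.\tag{2.2}$$
In case (N), Hardy's inequality shows that it is equivalent to the $\dot H^1\times L^2$ norm of $r^{-k}(z_0,z_1)$.

Set $n_j=Q(+\infty)\sum_{i=j}^J\iota_i$. Thus $n_j=0$ in case (N), and $n_j\in\{0,\pi\}$ in case (W).

### Coordinates

Inside the cone $r<t$ put
$$t=e^{-s}\cosh\chi,\qquad r=e^{-s}\sinh\chi,\qquad y=e^x=2\tanh(\chi/2).$$
The region $x\le0$ is $r\le\frac45t$. Since $\partial_x=\sinh\chi\,\partial_\chi$, we get
$$\mathcal R(z)=z_{xx}-g(z)-\omega Dz,\qquad D=\partial_s^2-\partial_s,\qquad\omega=\sinh^2\chi=\frac{y^2}{(1-y^2/4)^2}.\tag{2.3}$$
With $\tau=|\log t|$, we have for $x\le 0$
$$\begin{gathered}0\le s-\tau\lesssim y^2,\qquad x=\log(r/t)+O(y^2),\\ r\partial_r=\cosh\chi\,\partial_x+\sinh^2\chi\,\partial_s,\qquad r\partial_t=-\sinh\chi\,(\partial_x+\cosh\chi\,\partial_s).\end{gathered}\tag{2.4}$$

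### The scales

In both theorems the hypothesis on $\beta$ says exactly that
$$\gamma:=\min\{k\beta,\ 1-(k-2)\beta\}>\tfrac12 .$$
Note that $\gamma\le1$. We define $\lambda_j(t)=t\,b_j(|\log t|)$, where $b_1(s)=s^{-\beta}$ and the other $b_j$ are as follows.

*The power case: $k>2$ or $J=1$.* Let $I=\int_{\mathbb R}e^{2x}Q'(x)^2dx$ and $c_*=I/(2k^2\kappa^2)$. For $0\le j\le J$ put $b_j=c_js^{-\beta_j}$, where $c_1=1$, $\beta_1=\beta$, and
$$(k-2)\beta_j=k\beta_{j-1}+1,\qquad c_j^{k-2}=c_*\beta_jc_{j-1}^k\qquad(1\le j\le J).\tag{2.5}$$
Equivalently,
$$2k^2\kappa^2\,(b_j/b_{j-1})^k=I\beta_jb_j^2/s.\tag{2.6}$$
Then $\beta_0<0<\beta_1<\dots<\beta_J$ and $k\beta_0\le-\gamma$. The auxiliary scale $b_0$ tends to infinity. It describes the small radiation term.

*The remaining case: $d=6$, $J\ge2$.* We obtain $b_j$ from $\ell=b_{j-1}$ by the next lemma.

**Lemma 3.** *Let $\ell>0$ be smooth, with $\ell\to0$ and $\ell'\to0$ as $s\to\infty$. For large $s$ there is a positive decreasing solution of*
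$$Db=30\,\ell^{-2}b\tag{2.7}$$
*such that $\ell b'/b\to-\sqrt{30}$, $b'\to0$, and $b=o(\ell^N)$ for every $N$.*

*Proof.* For $\eta=-\ell b'/b$, the equation reads
$$\ell\eta'=\eta^2+(\ell+\ell')\eta-30 .$$
For large $s$ the interval $[5,6]$ is invariant under the backward flow. A subsequential limit of the solutions with $\eta(n)=5$ therefore stays in $[5,6]$ for all large $s$.

Fix $a>0$. If $|\eta-\sqrt{30}|\ge a$ at a sufficiently late time, then $\eta$ moves away from $\sqrt{30}$ at speed $\gtrsim a/\ell$ and leaves $[5,6]$. Hence $\eta\to\sqrt{30}$.

Put $b=\exp(-\int\eta/\ell)$. Then $(\log(b/\ell^N))'=-(\eta+N\ell')/\ell\le-4/\ell$ for large $s$. So $b=o(\ell^N)$, and $b'=-\eta b/\ell\to0$. ∎

Since $\lambda_j''=(Db_j)/t$, these scales have the properties stated in the theorems. In all cases, for $1\le j\le J$ and large $s$,
$$b_j\text{ is decreasing},\qquad b_j\le s^{-\beta},\qquad b_j'\to0.\tag{2.8}$$

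### Approximate towers

Write
$$\xi_j=\log b_j(s),\qquad X_j=\operatorname{Re}\xi_j,\qquad Q_j=\iota_jQ(x-\xi_j),\qquad\Pi_j=e^{-k|x-X_j|}.$$
The real part is there because $s$ will later be complex.

**Definition.** An *approximate tower of order $M$* is a smooth real function $z(x,s)$ on $(-\infty,0]\times[s_0,\infty)$ with the following properties.

- **(A1)** $|\mathcal R(z)|\lesssim s^{-1}y^M$.
- **(A2)** $z=\sum_{j=1}^JQ_j+f$, where $|f|+|f_x|+|f_s|\le o(1)\sum_{j=1}^J\Pi_j+Cs^{-\gamma}y$. Here $o(1)\to0$ as $s\to\infty$, uniformly in $x$.
- **(A3)** $z=O(y^k)$, locally uniformly in $s$.

Sections 3 and 4 show that the theorems follow if approximate towers of every order exist. Sections 5 and 6 construct them. Implicit constants may depend on $k,J,\beta,M$ and on the number of iteration steps.

## 3. Removing an error that vanishes on the axis

Let $\varepsilon(t)=|\log t|^{-\gamma}$, with $\gamma>\frac12$.

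**Proposition 4.** *For every $K$ there is $M=M(g,K)$ with the following property. Let $Z$ be smooth for $r>0$ and small $t>0$. Suppose that $|Z|\le K$, that $Z$ equals a constant zero of $g$ for $r\ge\frac45t$, and that*
$$|\mathcal R(Z)|\lesssim\varepsilon(t)(r/t)^M.$$
*Then for every $\delta>0$ there are $t_0>0$ and a continuous function $h$ on $\{0<t\le t_0,\ r>0\}$ such that:*

1. *$\mathcal R(Z+h)=0$ in the sense of distributions.*
2. *$h=0$ for $r\ge1$, and $h=O(r^k)$ locally uniformly in $t$.*
3. *$(h,h_t)\in C((0,t_0];\mathcal E)$, and as $t\to0$ it converges in $\mathcal E$ to a limit of norm less than $\delta$.*

*Proof.* Replace $g$ by a globally Lipschitz function that agrees with it on $[-K-1,K+1]$. We will obtain $|h|\le1$, so this is harmless. Put $L=\operatorname{Lip}(g)+\frac14$ and fix $M\ge\max(k+2,\,8L+1)$.

Let $q=t-r$, $v=t+r$, and $h=r^{-1/2}\psi$. The equation becomes
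$$\psi_{qv}=-\frac{N(\psi)}{(v-q)^2},\qquad N(\psi)=r^{1/2}\Big[g(Z+h)-g(Z)-\frac h4-\mathcal R(Z)\Big].\tag{3.1}$$
We have $|N(\psi)-N(\tilde\psi)|\le L|\psi-\tilde\psi|$.

Take $v_0$ small. All constants below are independent of $v_0$. On $(0,v_0]$ the function $\varepsilon$ increases and $v^{-1/4}\varepsilon(v)$ decreases. Therefore
$$\int_a^{v_0}v^{-3/2}\varepsilon(v)\,dv\le4a^{-1/2}\varepsilon(a).\tag{3.2}$$

*Step 1: inside the cone.* On $\{0\le q<v\le v_0\}$ we solve
$$\psi(q,v)=\int_q^v\!\int_q^{v'}\frac{N(\psi)(q',v')}{(v'-q')^2}\,dq'\,dv'.\tag{3.3}$$
Use the weight $\mu(q,v)=v^{1/2}\varepsilon(v)(1-q/v)^M$. Since $1-q/v\ge r/t$, we have $|N(0)|\lesssim\mu$. Moreover,
$$\begin{aligned}\int_q^v\!\int_q^{v'}\frac{\mu(q',v')}{(v'-q')^2}\,dq'dv'&=\frac1{M-1}\int_q^v\frac{\varepsilon(v')}{\sqrt{v'}}\Big(1-\frac q{v'}\Big)^{M-1}dv'\\&\le\frac{2(\sqrt v-\sqrt q)}{M-1}\,\varepsilon(v)\Big(1-\frac qv\Big)^{M-1}\le\frac{2\mu(q,v)}{M-1}.\end{aligned}$$
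So the right side of (3.3) is a contraction on continuous functions with norm $\sup|\psi|/\mu$. Its fixed point solves (3.1), and $|\psi|+|N(\psi)|\lesssim\mu$. Differentiating (3.3) and using (3.2) gives
$$|h|\lesssim\varepsilon(v)(r/t)^{M-\frac12},\qquad\frac{|\psi|}r+|\psi_v|\lesssim\frac{\varepsilon(v)}{\sqrt v},\qquad|\psi_q|\lesssim\frac{\varepsilon(q)}{\sqrt q}.\tag{3.4}$$
The functions $\psi$ and $\psi_v$ are continuous up to $q=0$, and $\psi_q$ is continuous for $q>0$.

*Step 2: outside the cone.* Let $\psi_0(v)=\vartheta(v/v_0)\psi(0,v)$, where $\vartheta$ is smooth, equals $1$ on $[0,\frac12]$, and vanishes near $1$. On $\{-v\le q\le0,\ 0<v\le v_0\}$ we solve
$$\psi(q,v)=\psi_0(v)-\int_v^{v_0}\!\int_q^0\frac{N(\psi)(q',v')}{(v'-q')^2}\,dq'\,dv'.\tag{3.5}$$
In this region $N(0)=0$. Use the weight $\tilde\mu=v^{1/2}\varepsilon(v)e^{M|q|/v}$. By (3.2),
$$\int_v^{v_0}\!\int_q^0\frac{\tilde\mu(q',v')}{(v'-q')^2}\,dq'dv'\le\int_v^{v_0}\frac{\varepsilon(v')}{v'^{3/2}}\,dv'\int_q^0e^{M|q'|/v}\,dq'\le\frac4M\,\tilde\mu(q,v).$$
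So we again have a contraction. The fixed point is $C^1$ and solves (3.1). Since $|q|\le v$, it satisfies
$$|h|\lesssim\varepsilon(v),\qquad\frac{|\psi|}r+|\psi_q|+|\psi_v|\lesssim\frac{\varepsilon(v)}{\sqrt v}.\tag{3.6}$$
It vanishes with its first derivatives on $v=v_0$. We extend it by zero to $v>v_0$.

*Step 3: gluing and energy.* Let $t_0=v_0/4$. For $t\le t_0$, both $\psi$ and $\psi_v$ match across $q=0$. Hence (3.1) holds across the cone in distributions. For small $v_0$ we have $|h|\le1$. This proves 1, and 2 follows from (3.4).

The squared $\mathcal E$-norm has density $\lesssim(\psi_q^2+\psi_v^2+\psi^2/r^2)\,dr$. By (3.4), the region $r<t$ contributes at most
$$C\varepsilon(2t)^2+C\int_0^t\varepsilon(q)^2\frac{dq}q\lesssim|\log t|^{1-2\gamma}\to0 .$$
The functions $\psi_q,\psi_v,\psi/r$ are continuous off the cone. By (3.4) and (3.6), their squares are uniformly integrable in $r$, locally uniformly in $t>0$. This gives continuity in $\mathcal E$.

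For $r>t\ge0$ these functions are dominated by $Cr^{-1/2}\varepsilon(r)\mathbf 1_{r\le v_0}\in L^2(dr)$. By dominated convergence, $(h,h_t)(t)\to(h,h_t)(0)$ in $\mathcal E$. The limit has squared norm $\lesssim|\log v_0|^{1-2\gamma}$, which is less than $\delta^2$ for small $v_0$. ∎

## 4. Reduction to approximate towers

**Proposition 5.** *If approximate towers of every order exist, then Theorems 1 and 2 hold.*

*Proof.* Let $K=J\sup Q+1$, take $M=M(g,K)$ from Proposition 4, and let $z$ be an approximate tower of order $M$. Let $\zeta(x)$ be a smooth cutoff with values in $[0,1]$, equal to $1$ for $x\le-1$ and to $0$ for $x\ge-\frac12$. Put
$$Z=n_1+\zeta\,(z-n_1),$$
and extend $Z$ by $n_1$ to $r\ge\frac45t$. By (A2), $|Z|\le K$ for small $t$.

*The error.* We have
$$\mathcal R(Z)=\zeta\mathcal R(z)+\big[2\zeta'z_x+\zeta''(z-n_1)+\zeta g(z)-g(Z)\big].$$
The bracket is supported in $-1\le x\le-\frac12$. There $|z-n_1|+|z_x|\lesssim b_1^k+s^{-\gamma}\lesssim s^{-\gamma}$. Since $s\ge\tau$, it follows that $|\mathcal R(Z)|\lesssim\varepsilon(t)(r/t)^M$. Proposition 4 gives a solution $Z+h$.

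*The profile.* We claim that
$$\Big\|\Big(Z(t)-\sum_{j=1}^J\iota_jQ\big(\log(r/\lambda_j(t))\big),\ Z_t(t)\Big)\Big\|_{\mathcal E}\to0.\tag{4.1}$$
Put $\bar Q=Q-Q(+\infty)$ and $\rho_j=\log(r/\lambda_j(t))$. The first component in (4.1) equals
$$\zeta f+\sum_{j=1}^J\iota_j\big[\zeta\bar Q(x-\xi_j)-\bar Q(\rho_j)\big].$$
Fix $j$ and write $b=b_j(\tau)$. By (2.4) and (2.8):

- If $y\le\sqrt b$, then $b_j(s)=b(1+o(1))$, so $x-\xi_j=\rho_j+o(1)$.
- If $\sqrt b\le y\le1$, then $b_j(s)/y\le b/y\lesssim e^{-\rho_j}$, and $\rho_j\to+\infty$ uniformly.

In both regions $\Pi_j\lesssim e^{-k|\rho_j|}$. Since $k\ge2$, we also have
$$y|\partial_sQ_j|\lesssim|b_j'(s)|\,\frac y{b_j(s)}\,\Pi_j\le o(1)\,e^{-|\rho_j|}.$$

Consider the $j$-th bracket, its $r\partial_r$ derivative, and $r\partial_t[\zeta\bar Q(x-\xi_j)]$. By (2.4), all three are $o(e^{-|\rho_j|})$ in the first region and $O(e^{-|\rho_j|})$ for all larger $r$. So they tend to zero in $L^2(dr/r)=L^2(d\rho_j)$. The term $\zeta f$ tends to zero in $\mathcal E$ by (A2) and (2.4). This proves (4.1).

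By (A2), $|z|+|z_x|+|z_s|\lesssim y$ locally uniformly in $s$. Hence $(Z,Z_t)$ depends continuously on $t>0$ in the $\mathcal E$-distance. Together with Proposition 4, this gives the continuity and the asymptotics asserted in both theorems.

*The axis.* By (A3) and Proposition 4, $u=r^{-k}(Z+h)$ is bounded, locally uniformly in $t>0$. For $r>0$ it solves a wave equation in $2k+2$ space dimensions with locally bounded right side. Cutting off a test function at $r\sim a$ produces an error $O(a^{2k})$, so the equation also holds across $r=0$.

In case (N), $u$ has compact support in space, so the nonlinearity lies in $L^1_{t,\rm loc}L^2$. Thus $u$ satisfies Duhamel's formula and the Strichartz bounds locally in time. It is therefore the solution given by the standard Cauchy theory [BCLPZ]. It is bounded in $\dot H^1\times L^2$ and has no strong limit as $t\to0$, so it blows up at $t=0$ and is of type II. ∎

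## 5. Renormalization in the power case

Assume $k>2$ or $J=1$. In this section primes on functions of $x$ denote $\partial_x$. We let $s$ be complex, so that Cauchy's inequalities control all $s$-derivatives.

A *sector* is a set $\{|s|>s_0,\ |\arg s|<\theta\}$. We always take $s_0$ large, and $\theta<\pi/4$ so small that $|\operatorname{Im}\xi_j|\le\pi/(4k)$ for $0\le j\le J$. Put
$$P=\sum_{j=0}^JQ_j,\qquad\Pi=\sum_{j=0}^J\Pi_j .$$
We have $X_J<\dots<X_1<0<X_0$, and all gaps in this chain tend to infinity with $|s|$. Define
$$m_j=\tfrac12(X_j+X_{j-1})\quad(1\le j\le J),\qquad m_{J+1}=-\infty,\qquad m_0=+\infty.$$
On $[m_{j+1},m_j]$ the largest of the $\Pi_i$ is $\Pi_j$, so $\Pi\asymp\Pi_j$ there.

In case (N), we extend $g(z)=k^2z-z^{1+2/k}$ holomorphically to $\operatorname{Re}z>0$. Since $|\arg\cosh(x-\xi_j)|\le|\operatorname{Im}\xi_j|$, each $Q_j$ has argument at most $\pi/4$ in modulus. The same holds for $P$, and $|P|\asymp\Pi$. Fix $\eta_0>0$ with $\eta_0\Pi\le|P|/2$. Then the disc $|z-P|\le\eta_0\Pi$ lies in the right half-plane. In case (W), $g$ is entire and we take $\eta_0=1$.

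Let $G(z)=\int_0^zg$. For $|z-P|\le\eta_0\Pi$ we have the following three estimates:
$$|g'(z)-k^2|\lesssim\Pi^{2/k},\qquad\text{and}\qquad\int_{\mathbb R}\Pi^{2/k}dx\lesssim1;\tag{5.1}$$
$$\Big|g(P)-\sum_ig(Q_i)\Big|\lesssim\Pi_j^{2/k}\sum_{i\ne j}\Pi_i\qquad\text{on }[m_{j+1},m_j];\tag{5.2}$$
$$g(z)=k^2(z-n_j)+O(\Pi^{1+\frac2k}),\quad G(z)=\tfrac{k^2}2(z-n_j)^2+O(\Pi^{2+\frac2k})\quad\text{on }[X_j,m_j],\ j\ge1.\tag{5.3}$$
In case (N) they follow from the formula for $g$ and the mean value inequality. In case (W) they follow in the same way from three facts: $g$ and $G$ are $\pi$-periodic; $g'(z)-k^2=-2k^2\sin^2z$; and $Q_i$ is within $O(\Pi_i)$ of $\pi\mathbb Z$. There one even gets $\Pi^2$ in place of $\Pi^{2/k}$.

Call $z(x,s)$ *admissible* if it is defined for $x\le0$ and $s$ in a sector, is smooth, is holomorphic in $s$, is real for real $s$, and satisfies
$$|z-P|+|z'-P'|=o(\Pi)\qquad\text{as }|s|\to\infty,\text{ uniformly in }x\le0.\tag{5.4}$$

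We need one linear estimate.

**Lemma 6.** *Suppose $f''-k^2f=Vf+E$ on $(x_0,x_1)$, where $x_0\ge-\infty$ and $\int|V|\le A$. Put $[f](x)=e^{-kx}(|f|+|f'|)$. Then*
$$[f](x)\le C_A\Big(\limsup_{x'\downarrow x_0}\,[f](x')+\int_{x_0}^xe^{-kx'}|E(x')|\,dx'\Big).$$

*Proof.* Use variation of constants with the kernel $k^{-1}\sinh k(x-x')$. This kernel and its derivative are $O(e^{k(x-x')})$ for $x'\le x$. Then apply Gronwall's inequality to $[f]$. ∎

The next lemma is the main step. It shows that the radial equation, started with the data of the innermost bubble, reproduces the whole tower.

**Lemma 7.** *Let $\tilde z$ be admissible and put $F=\omega D\tilde z$. On a smaller sector, the solution of*
$$z''=g(z)+F,\qquad e^{-kx}(z,z')\to\kappa b_J^{-k}\,(1,k)\quad(x\to-\infty)\tag{5.5}$$
*exists for all $x\le0$ and is admissible.*

*Proof.* **Step 0: preliminaries.** The weight $\Pi$ changes by a bounded factor on discs of radius $c|s|$ about $s$. Also $\partial_sQ_j=\beta_jQ_j'/s$. So Cauchy's inequalities give, on a smaller sector,
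$$F=-\frac\omega s\Big(\sum_j\beta_jQ_j'+o(\Pi)\Big),\qquad|F|\lesssim\frac{e^{2x}\,\Pi}{|s|}.\tag{5.6}$$
Near $x=-\infty$ we solve
$$z=\kappa b_J^{-k}e^{kx}+\int_{-\infty}^x\frac{\sinh k(x-x')}k\,\big(g(z)-k^2z+F\big)(x')\,dx'\tag{5.7}$$
by contraction in the norm $\sup e^{-kx}|z|$, in a small ball around the first term. This works locally uniformly in $s$, because there $g'(z)-k^2=O(e^{2x})$ and $F=O(e^{(k+2)x})$. The solution is smooth, holomorphic in $s$, and real for real $s$, for as long as it stays in the domain of $g$.

Take any sequence of points $s$ in the smaller sector with $|s|\to\infty$. All $o(\cdot)$ terms refer to this sequence. Put $f=z-P$. Since $\iota_J=1$, and $b_i^{-k}=o(|b_J|^{-k})$ for $i<J$,
$$\lim_{x\to-\infty}\frac{|f|+|f'|}{\Pi}=o(1).\tag{5.8}$$
Let $x^*\le0$ be maximal such that $z$ exists and $|f|+|f'|\le\eta_0\Pi$ on $(-\infty,x^*]$.

We will show that $|f|+|f'|=o(\Pi)$ uniformly on $(-\infty,x^*]$. By continuity this forces $x^*=0$ for large $|s|$. Since the sequence is arbitrary, the lemma follows.

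From now on every interval is intersected with $(-\infty,x^*]$. We prove the estimate on $[m_{j+1},m_j]$ for $j=J,J-1,\dots,0$ in turn. At the left endpoint it holds by the previous stage, or by (5.8) if $j=J$.

**Step 1: across the $j$-th bubble.** We have $f''-k^2f=Vf+E$, with
$$V=\int_0^1\big(g'(P+af)-k^2\big)\,da,\qquad E=F+g(P)-\sum_ig(Q_i).$$
By (5.1), $\int|V|\lesssim1$. By (5.2), (5.6), and the inequality $e^{-k(x-X_j)}\Pi_j\le1$,
$$e^{-k(x-X_j)}|E|\lesssim\frac{e^{2x}}{|s|}+e^{-2|x-X_j|}\sum_{i\ne j}\frac{\Pi_i}{\Pi_j}\qquad\text{on }[m_{j+1},m_j].$$
The ratios $\Pi_i/\Pi_j$ are at most $1$, and they tend to $0$ when $x-X_j$ stays bounded. Hence the integral of the right side is $o(1)$. Lemma 6 gives
$$|f|+|f'|\le o(1)\,e^{k(x-X_j)}\qquad\text{on }[m_{j+1},m_j].$$

For $j=0$ this is the desired estimate, because $x\le0<X_0$. For $j\ge1$, choose $L\to\infty$ so slowly that $X_j+L<m_j$ and that the last $o(1)$, multiplied by $e^{2kL}$, still tends to zero. The desired estimate then holds on $(-\infty,X_j+L]$. It remains to treat $[X_j+L,m_j]$.

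**Step 2: the Hamiltonian after the bubble.** Let $H=\frac12z'^2-G(z)$. Then $H(-\infty)=0$ and $H'=Fz'$. Since $k\ge2$, on $(-\infty,m_j]$ we have
$$|Fz'|\lesssim\frac{e^{2x}\Pi^2}{|s|}\lesssim\frac{|b_j|^2}{|s|}\,e^{-2|x-X_j|}.$$
When $x-X_j$ stays bounded, Step 1 and (5.6) give
$$Fz'=-\frac{\beta_jb_j^2}s\Big(e^{2(x-\xi_j)}Q'(x-\xi_j)^2+o(1)\Big).$$
Shifting the contour shows that $\int_{\mathbb R}e^{2(x-\xi_j)}Q'(x-\xi_j)^2dx=I$. By (2.6), uniformly on $[X_j+L,m_j]$,
$$H=-\frac{I\beta_jb_j^2}s\,(1+o(1))=-2k^2a_+a_-\,(1+o(1)),\tag{5.9}$$
where
$$a_-=\iota_{j-1}\kappa\, e^{-k(x-\xi_j)},\qquad a_+=\iota_{j-1}\kappa\, e^{k(x-\xi_{j-1})}.$$

**Step 3: the neck.** On $[X_j+L,m_j]$ we have $|a_+|\le|a_-|\asymp\Pi=o(1)$. The asymptotics of $Q$ at $\pm\infty$ give, in both cases (N) and (W),
$$P-n_j=a_++a_-+o(\Pi),\qquad P'=k(a_+-a_-)+o(\Pi).$$
Put $z_\pm=\frac12(z-n_j\pm z'/k)$. It suffices to show that $z_\pm=a_\pm+o(\Pi)$.

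By (5.3) and (5.5), $z_-'=-kz_-+O(\Pi^{1+2/k}+|F|)$. Therefore
$$\Big(\frac{z_-}{a_-}\Big)'=O\Big(e^{-2(x-X_j)}+\frac{e^{2x}}{|s|}\Big).$$
The integral of the right side over the interval is $o(1)$. By Step 1, $z_-/a_-=1+o(1)$ at $X_j+L$. Hence $z_-=a_-(1+o(1))$ throughout.

By (5.3), $H=-2k^2z_+z_-+O(\Pi^{2+2/k})$. Comparing with (5.9) and dividing by $z_-$ gives
$$z_+=a_+(1+o(1))+O(\Pi^{1+2/k})=a_++o(\Pi).$$
This completes the induction. ∎

**Proposition 8.** *In the power case, approximate towers of every order $M$ exist.*

*Proof.* Let $z_0=P$. Obtain $z_{n+1}$ from $\tilde z=z_n$ by Lemma 7, shrinking the sector at each of the finitely many steps. Put $\delta_n=z_{n+1}-z_n$. By (2.3),
$$\mathcal R(z_{n+1})=-\omega D\delta_n .$$
We claim that
$$|\delta_n|\lesssim|s|^{k\beta_J-n}\,y^{k+2n}.\tag{5.10}$$
For $n=0$ this follows from $|\delta_0|\lesssim\Pi\lesssim|b_J|^{-k}y^k$.

For $n\ge1$, the functions $z_{n+1}$ and $z_n$ have the same data at $-\infty$, and
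$$\delta_n''-k^2\delta_n=V_n\delta_n+\omega D\delta_{n-1},\qquad V_n=\int_0^1\big(g'(z_n+a\delta_n)-k^2\big)\,da.$$
By (5.1), $\int|V_n|\lesssim1$. By the induction hypothesis and Cauchy's inequalities, $|\omega D\delta_{n-1}|\lesssim|s|^{k\beta_J-n}y^{k+2n}$. Lemma 6 now gives (5.10).

It follows that $|\mathcal R(z_{n+1})|\lesssim|s|^{k\beta_J-n-1}y^{k+2n+2}$. For large $n$ this is (A1). Property (A2) follows from (5.4), Cauchy's inequality, and $\Pi_0\lesssim|s|^{k\beta_0}y^k\le|s|^{-\gamma}y$. Property (A3) follows from (5.7). ∎

This proves Theorem 2. It also proves Theorem 1 when $d\ge7$ or $J=1$.

## 6. Towers in dimension six

Now $k=2$, $\kappa=24$, and $W_b(y)=24b^2(b^2+y^2)^{-2}$. We work with the polynomial $g(z)=4z-z^2$. This is legitimate because the towers we construct are positive for real $s$. With $\Delta=\partial_y^2+\frac5y\partial_y$,
$$y^{-4}\mathcal R(y^2w)=\Delta w+w^2-\tilde\omega Dw,\qquad\tilde\omega=\omega/y^2=1+O(y^2).\tag{6.1}$$

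Fix $M$. Put $\ell_1=1$, and $\ell_j=b_{j-1}$ for $j\ge2$. We prove the following statement by induction on $j$. The constant $C$ may change from line to line.

**Proposition 9.** *There is an approximate tower $z^{(j)}=y^2w^{(j)}$ of order $M$, with scales $b_1,\dots,b_j$, such that $w^{(j)}\gtrsim1/s$ for real $s$. Moreover, for some $\theta>0$ and all large real $\sigma$, the functions $b_j$ and $z^{(j)}$ extend holomorphically to the disc $|s-\sigma|<\theta\ell_j(\sigma)$. On that disc, uniformly in $\sigma$,*
$$\Big|\frac{b_j(s)}{b_j(\sigma)}-1\Big|\le\frac1{10},\qquad\int_{-\infty}^0|z^{(j)}|\,dx\lesssim1,\qquad|w^{(j)}-24b_j^{-2}|\lesssim|b_j|^{-C}y^2.\tag{6.2}$$

*Proof.* For $j=1$, take the tower of Proposition 8 with $J=1$. The first two bounds in (6.2) are clear. The third follows from (5.7), since $|z|^2+|F|\lesssim|b_1|^{-4}y^4$. For real $s$ we have $z\ge P/2\gtrsim b_0^{-2}y^2\asymp y^2/s$.

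Let $j\ge2$. Write
$$\ell=b_{j-1},\qquad b=b_j,\qquad z^o=y^2w^o=z^{(j-1)},\qquad A=24\ell^{-2}.$$

Since $\ell=o(\ell_{j-1})$, the induction hypothesis applies on the discs $|s-\sigma|<\ell(\sigma)$ for large $\sigma$. In the variable $(s-\sigma)/\ell(\sigma)$, equation (2.7) has bounded holomorphic coefficients, and $b/b(\sigma)$ has bounded Cauchy data by Lemma 3. So $b$ extends holomorphically, and the first bound in (6.2) holds for small $\theta$.

In the estimates below, $b$ and $\ell$ stand for their moduli. We shrink $\theta$ finitely many times. By Cauchy's inequalities, each $s$-derivative then costs a factor $O(\ell^{-1})$. In particular,
$$|W_b|\asymp\frac{b^2}{(b+y)^4},\qquad|DW_b|\lesssim\ell^{-2}|W_b| .$$
By Lemma 3 and (2.8), $\ell^{-C}b=o(1/\sigma)$ for every $C$.

**Step 1: the first correction.** Let $T$ be the regular solution on $y\ge0$ of
$$\Delta T+2W_bT=DW_b,\qquad T(0)=0 .$$
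Since $\int_{\mathbb R} y^2|W_b|\,dx\lesssim1$, Lemma 6 applied to $y^2T$ gives $|T|\lesssim\ell^{-2}$. Integrating $(y^5T_y)_y=y^5(DW_b-2W_bT)$ then shows that $T$ has a limit $T_\infty$ as $y\to\infty$, and that
$$|yT_y|\lesssim\frac{\ell^{-2}b^2y^2}{(b+y)^4},\qquad|T|\lesssim\frac{y^2}{\ell^2b^2},\qquad|T-T_\infty|\lesssim\frac{\ell^{-2}b^2}{(b+y)^2}.\tag{6.3}$$

To compute $T_\infty$, let
$$\Phi=\partial_bW_b=\frac{48b(y^2-b^2)}{(y^2+b^2)^3}.$$
It solves $(\Delta+2W_b)\Phi=0$. For $b>0$, and hence for our complex $b$ by analyticity,
$$\int_0^\infty\Phi^2y^5\,dy=\frac{48^2}2\int_0^\infty\frac{a^2(1-a)^2}{(1+a)^6}\,da=\frac{48^2}{15}.$$
This does not depend on $b$, so $\int_0^\infty\Phi\,\partial_b\Phi\,y^5dy=0$. Also $DW_b=(Db)\Phi+(\partial_sb)^2\partial_b\Phi$. Integrating the identity $\big(y^5(T_y\Phi-T\Phi_y)\big)_y=y^5\Phi\,DW_b$ over $(0,\infty)$ gives
$$192\,b\,T_\infty=\frac{48^2}{15}\,Db .$$
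By (2.7), $T_\infty=\frac45\,Db/b=A$. So the correction generated by the new bubble matches the central value of the old tower.

**Step 2: matching.** Put
$$Y_0=z^o+y^2(W_b+T-A).$$
By (6.1) and the equations for $W_b$ and $T$,
$$\begin{aligned}y^{-4}\big(\mathcal R(Y_0)-\mathcal R(z^o)\big)={}&2W_b(w^o-A)+(T-A)(2w^o+T-A)\\&+(1-\tilde\omega)DW_b-\tilde\omega D(T-A).\end{aligned}$$
By the induction hypothesis, $|w^o-A|\lesssim\ell^{-C}y^2$. Together with (6.3), this shows that each of the four terms is $O(\ell^{-C}b^2(b+y)^{-2})$ for $y\le1$. Hence $F_0:=\mathcal R(z^o)-\mathcal R(Y_0)$ satisfies
$$|F_0|\lesssim\ell^{-C}y^3\min(y,b).$$
Again by (6.3), $y^2(T-A)$ and its $x$-derivative are $O(\ell^{-2}by)$. In particular $\int_{-\infty}^0|Y_0|\,dx\lesssim1$.

**Step 3: iteration.** For $n\ge0$ solve
$$\partial_x^2\delta_n-4\delta_n=-(2Y_n+\delta_n)\delta_n+F_n,\qquad y^{-2}(\delta_n,\partial_x\delta_n)\to0\quad(x\to-\infty),$$
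and put
$$Y_{n+1}=Y_n+\delta_n,\qquad F_{n+1}=\omega D\delta_n.$$
Local existence near $-\infty$ and holomorphy in $s$ follow as for (5.7).

Suppose that $\int|Y_n|\,dx\lesssim1$ and $|F_n|\lesssim\ell^{-C}y^{3+2n}\min(y,b)$. As long as $\int|\delta_n|\,dx\le1$, Lemma 6 gives
$$|\delta_n|+|\partial_x\delta_n|\lesssim\ell^{-C}y^{3+2n}\min(y,b).\tag{6.4}$$
This bound implies $\int|\delta_n|\,dx\lesssim\ell^{-C}b=o(1)$. By continuity, $\delta_n$ exists and satisfies (6.4) for all $x\le0$. Cauchy's inequalities then give the two assumptions at step $n+1$.

By construction, $\mathcal R(Y_{n+1})=\mathcal R(Y_n)+F_n-F_{n+1}$. Therefore
$$\mathcal R(Y_n)=\mathcal R(z^o)-F_n .$$

**Step 4: conclusion.** Take $z^{(j)}=Y_n$ with $3+2n\ge M$. Then (A1) holds, because $\ell^{-C}b=o(1/\sigma)$.

The function $z^{(j)}-z^o-y^2W_b$ and its first derivatives in $x$ and $s$ are $O(\ell^{-C}by)$. Since $y^2W_b=Q(x-\log b)$, this gives (A2) and the second bound in (6.2).

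Next,
$$w^{(j)}-24b^{-2}=(w^o-A)+(W_b-24b^{-2})+T+y^{-2}\sum_{i<n}\delta_i .$$
Each term is $O(b^{-C}y^2)$, by the induction hypothesis, the formula for $W_b$, (6.3) and (6.4). This gives (A3) and the third bound in (6.2).

Finally, for real $s$, (6.3) gives
$$|T-A|\le C\ell^{-2}b\,W_b^{1/2}\le W_b+C\ell^{-4}b^2 .$$
Hence $w^{(j)}\ge w^o-O(\ell^{-C}b)\gtrsim1/s$. ∎

Proposition 9 with $j=J$, together with Proposition 5, completes the proof of Theorem 1. ∎

## References

[BCLPZ] A. Bulut, M. Czubak, D. Li, N. Pavlović, X. Zhang, *Stability and unconditional uniqueness of solutions for energy critical wave equations in high dimensions*, Comm. PDE 38 (2013).

[CHS] X. Chen, J. Holmer, S. Shen, *Conformal oscillation, a global Kelvin tower, and concentric Type II blow-up for the three-dimensional quintic wave equation*, arXiv:2611.41699.

[DDM] M. del Pino, J. Dolbeault, M. Musso, *"Bubble-tower" radial solutions in the slightly supercritical Brezis–Nirenberg problem*, J. Differential Equations 193 (2003).

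[DKM] T. Duyckaerts, C. Kenig, F. Merle, *Soliton resolution for the radial critical wave equation in all odd space dimensions*, Acta Math. 230 (2023).

[HK] S. Hwang, K. Kim, *Construction of infinite time bubble tower solutions to critical wave maps equation*, arXiv:2603.01793.

[HR] M. Hillairet, P. Raphaël, *Smooth type II blow-up solutions to the four-dimensional energy-critical wave equation*, Anal. PDE 5 (2012).

[J1] J. Jendrej, *Construction of type II blow-up solutions for the energy-critical wave equation in dimension 5*, J. Funct. Anal. 272 (2017).

[J2] J. Jendrej, *Construction of two-bubble solutions for energy-critical wave equations*, Amer. J. Math. 141 (2019).

[JK] J. Jendrej, J. Krieger, *Concentric bubbles concentrating in finite time for the energy critical wave maps equation*, arXiv:2501.08396.

[JL] J. Jendrej, A. Lawrie, *Soliton resolution for the energy-critical nonlinear wave equation in the radial case*, Ann. PDE 9 (2023).

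[KP] J. Krieger, J. M. Palacios, *Long finite time bubble trees for two co-rotational wave maps*, arXiv:2602.22825.

[KS] J. Krieger, W. Schlag, *Full range of blow up exponents for the quintic wave equation in three dimensions*, J. Math. Pures Appl. 101 (2014).

[KST1] J. Krieger, W. Schlag, D. Tataru, *Slow blow-up solutions for the $H^1(\mathbb R^3)$ critical focusing semilinear wave equation*, Duke Math. J. 147 (2009).

[KST2] J. Krieger, W. Schlag, D. Tataru, *Renormalization and blow up for charge one equivariant critical wave maps*, Invent. Math. 171 (2008).

[KST3] J. Krieger, W. Schlag, D. Tataru, *Renormalization and blow up for the critical Yang–Mills problem*, Adv. Math. 221 (2009).

[RR] P. Raphaël, I. Rodnianski, *Stable blow up dynamics for the critical co-rotational wave maps and equivariant Yang–Mills problems*, Publ. Math. IHÉS 115 (2012).

[RS] I. Rodnianski, J. Sterbenz, *On the formation of singularities in the critical $O(3)$ $\sigma$-model*, Ann. of Math. 172 (2010).

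[S1] D. Samuelian, *Construction of blow-up solutions for the focusing energy-critical nonlinear wave equation in $\mathbb R^4$ and $\mathbb R^5$*, arXiv:2407.08444.

[S2] D. Samuelian, *On blow-up dynamics for the nonlinear wave equation and the harmonic map heat flow*, thesis, EPFL, 2026, arXiv:2611.06959.

[Sh] R. Shen, *Nonexistence of multi-bubble radial solutions to the 3D energy critical wave equation*, preprint.

[W] D. Wang, *Construction of type II blow-up solutions for the energy-critical wave equation with an inverse-square potential in dimension 3*, arXiv:2412.01815.
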